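# Agnostically Learning Halfspaces in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that agnostically learns halfspaces with arbitrary real weights over $\{0,1\}^n$, under an arbitrary distribution, to error $\mathrm{OPT}+\varepsilon$ in time
$$2^{\tilde O(n^{4/5}+n^{3/4}\varepsilon^{-3/2})}.$$
To our knowledge, no $2^{o(n)}$-time algorithm was previously known, even for majority functions and $\varepsilon=0.01$. The result extends to integer inputs with up to $n^{1/2-c}$ bits per coordinate. Over the cube, it gives subexponential-time agnostic learning of arbitrary functions of $n^{1/10-c}$ halfspaces. Previously, only functions of $O(\log n/\log\log n)$ halfspaces were known to be learnable in subexponential time, and only without noise.

## 1. Introduction

A halfspace is a function $h(x)=\operatorname{sign}(u\cdot x-\theta)$. In distribution-free agnostic learning [KSS94], the learner receives samples from an arbitrary distribution on pairs $(x,y)$ with $y\in\{\pm1\}$. With probability $0.99$, it must output a hypothesis of error at most $\mathrm{OPT}+\varepsilon$, where $\mathrm{OPT}$ is the least error of a function in the class. The hypothesis need not belong to the class. Our time bounds also bound the number of samples and the time to evaluate the hypothesis.

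### Previous results

**Agnostic learning.** For general halfspaces, the best known algorithms take exponential time, as exhaustive search does (see [Dan15]). Faster algorithms need one of the following restrictions:

- a special distribution [KKMS08], or a tail condition together with smoothing [KM25];
- a margin $\gamma$, with time $2^{\tilde O(1/\gamma)}$ [SSS11], which is already exponential for majority;
- a smaller class, such as disjunctions, where the time is $2^{\tilde O(n^{1/3})}$ for constant $\varepsilon$ [DKR25].

Majority has approximate degree $\Omega(n)$ [Pat92], which is a barrier to polynomial regression. Polynomial time is impossible under average-case or lattice assumptions [Dan16, Tie23].

**Several halfspaces, without noise.** Alman, Patel and Servedio [APS26] learn any function of $k$ halfspaces over $\mathbb R^n$ in time $2^{\sqrt n(\log n)^{O(k)}}$. Theirs was the first $2^{o(n)}$ bound even for an intersection of two halfspaces. It is nontrivial only for $k=O(\log n/\log\log n)$.

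Patel and Vempala [PV26] learn intersections of $k$ halfspaces with margin $\gamma$ in time $2^{O(\sqrt{n\log(1/\gamma)\log k})}\operatorname{poly}(k,1/\gamma)$. General halfspaces on the cube can have margin $2^{-\Theta(n\log n)}$ [Hås94], and there this bound is exponential.

### New results

For $b\ge1$, let $\mathcal X_b=\{x\in\mathbb Z^n:\|x\|_\infty\le2^b\}$. The Boolean cube lies in $\mathcal X_1$. For $0<\varepsilon<1/2$, put
$$Q=Q(n,b,\varepsilon)=\max\{n^{4/5}b^{2/5},\ n^{3/4}b^{1/4}\varepsilon^{-3/2}\}.$$
The notation $\tilde O$ hides powers of $\log n$, and $c>0$ denotes any constant.

**Theorem 1.** Halfspaces over $\mathcal X_b$, with arbitrary real weights, are agnostically learnable under arbitrary distributions in time $2^{\tilde O(Q)}$.

More generally, the class of all Boolean functions of $k$ halfspaces is agnostically learnable in time $2^{\tilde O(k\,Q(n,b,\varepsilon/k))}$.

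On the cube, the first bound is subexponential for $\varepsilon\ge n^{-1/6+c}$. The second is subexponential for constant $\varepsilon$ and $k\le n^{1/10-c}$.

**Corollary 2.**

(a) Consider depth-two threshold circuits $\operatorname{sign}(\sum_iw_ih_i)$ on the cube. Here the $h_i$ are arbitrary halfspaces, the $w_i$ are integers with $\sum_i|w_i|\le W$, and the sum never vanishes. These circuits are PAC learnable in time $2^{\tilde O(n^{4/5}+n^{3/4}W^{3/2})}\operatorname{poly}(1/\varepsilon)$. In particular, intersections and majorities of $n^{1/6-c}$ arbitrary halfspaces are learnable in subexponential time.

(b) For a distribution on the unit ball of $\mathbb R^n$, let $\mathrm{OPT}_\gamma=\inf_{\|u\|=1,\theta}\Pr[y(u\cdot x-\theta)\le\gamma]$. For constant $\varepsilon$ and any $\gamma\ge2^{-n^{1/2-c}}$, error $\mathrm{OPT}_\gamma+\varepsilon$ is achievable in time $2^{n^{1-\Omega(1)}}$.

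Our bounds depend on the precision of the examples, although not on that of the weights. For constant $k$ and noiseless labels, [APS26] remains faster and allows arbitrary real examples.

Theorem 1 follows from a structural result. From unlabeled data alone, we can compute one small linear space that approximates every halfspace.

**Theorem 3.** There is a randomized algorithm that takes $\varepsilon$ and a probability distribution $\nu_0$ with support $X\subseteq\mathcal X_b$, and runs in time $\operatorname{poly}(|X|)\,2^{\tilde O(Q)}$. It outputs $2^{\tilde O(Q)}$ functions on $X$, whose span $\mathcal V$ satisfies, for every halfspace $h$,
$$\mathbb E\Big[\min\big\{\|g-h\|_{L^1(\nu_0)}:\ g\in\mathcal V,\ \|g\|_\infty\le1\big\}\Big]\le5\varepsilon .$$
The bound on the number of functions does not depend on $|X|$.

### Proof idea

Write $h=\operatorname{sign}(a)$ with $a(x)=\langle u,x\rangle$. Suppose the data are isotropic and $|x|=O(\sqrt n)$. If $a$ is rarely much smaller than its standard deviation, a polynomial of degree about $\sqrt n/\varepsilon$ approximates $h$. The hard case is when much of the data lies very close to the hyperplane. We show that in this case $u$ can be recovered, up to a subexponential list, without labels.

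First, we split the distribution into *stable* pieces, on which all quadratic forms have small variance after a linear change of coordinates (Section 3).

Second, on a stable piece we consider
$$\frac{\mathbb E[(z+ix)e^{iz\cdot x}]}{\mathbb E[e^{iz\cdot x}]},\qquad z\in\mathbb C^n .$$
For standard Gaussian data this vanishes identically. Now let $z$ be a multiple of $u$ plus much larger complex Gaussian noise. For stable data, the noise still nearly cancels. If $a$ concentrates near zero, the multiple of $u$ does not cancel. So a guess that is only weakly correlated with $u$ yields an accurate estimate of $u$ (Sections 4 and 5).

Third, the estimate determines $h$ outside a thin slab, and we recurse inside the slab. A lattice-volume potential bounds the total cost of all the splitting (Section 6).

Guessing a weakly correlated Gaussian vector is an idea from [APS26]. The splitting step is related to Forster's transform [For02] and to outlier removal [DV04]. Similar lattice-volume potentials appear in cutting-plane methods [Jia22]. Variance bounds for quadratic forms are used for subspace recovery in [BK21]. Our estimator is related to those of non-Gaussian component analysis [BKSSM06] and Fourier PCA [GVX14].

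## 2. Conventions and parameters

We count arithmetic operations on reals. Elementary functions, Gaussian sampling, symmetric eigenproblems and convex quadratic programs are treated as polynomial-time primitives.

Append the coordinate $1$ to every point, and again call the dimension $n$. Then $0\notin X$. Every halfspace agrees on $X$ with $\operatorname{sign}(a)$ for some linear function $a$ that does not vanish on $X$.

If $n$ is bounded or $Q>n/\ln^{10}n$, then $n\log(n/\varepsilon)=\tilde O(Q)$ and Theorem 3 is standard. Draw $\operatorname{poly}(n/\varepsilon)$ points from $\nu_0$, and output one halfspace for each of their $(n/\varepsilon)^{O(n)}$ realizable labelings. The VC uniform convergence theorem gives the guarantee.

So assume that $n$ is large and $Q\le n/\ln^{10}n$. Set
$$\lambda=\frac{nb}{Q}=\min\{n^{1/5}b^{3/5},\,n^{1/4}b^{3/4}\varepsilon^{3/2}\},\qquad \Delta=20\lambda\sqrt n\ln n,\qquad N=\lceil\varepsilon^{-1}\ln^2n\rceil .$$
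The assumption gives $b\le\sqrt n/\ln^{25}n$ and $1/\varepsilon\le n^{1/6}/\ln^6n$. Direct substitution then gives
$$8\le\lambda\le\sqrt n/\ln^2n,\qquad \Delta\le n,\qquad N\le n^{1/6},\tag{1}$$
$$\lambda\sqrt n\le(\lambda n)^{2/3}\le Q,\qquad \varepsilon^{-2}\lambda^{1/3}n^{2/3}\le Q,\qquad \sqrt n/\varepsilon\le Q.\tag{2}$$
We write $|\nu|$ for the total mass of a nonnegative measure $\nu$.

## 3. Splitting into stable pieces

A *frame* $F$ is a subspace $E\subseteq\mathbb R^n$ spanned by integer vectors, together with an inner product on $E$. Let $r=\dim E$. Lengths $|x|$, inner products and matrices always refer to orthonormal coordinates of the current frame.

Let $\operatorname{covol}(F)$ be the covolume of the lattice $\mathbb Z^n\cap E$ in this inner product. Define the *height*
$$H(F)=r\ln(9n)-2\ln\operatorname{covol}(F).$$
The height is used only in the analysis. Call $F$ *admissible* if $E$ is spanned by integer vectors with $|x|^2\le3n$.

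**Lemma 4.** Let $F$ be admissible. Let $F'$ be its restriction to an $r'$-dimensional subspace $E'$ spanned by integer vectors. Then $H(F)\ge H(F')+r-r'$. In particular, $H(F)\ge0$.

*Proof.* Extend a basis of $\mathbb Z^n\cap E'$ to a basis of $E$, using $r-r'$ integer vectors of squared length at most $3n$. This basis generates a full-rank sublattice of $\mathbb Z^n\cap E$. Hence
$$\operatorname{covol}(F)\le\operatorname{covol}(F')\,(3n)^{(r-r')/2}.$$
Take logarithms and use $\ln3\ge1$. For the last claim, take $E'=0$. ∎

A pair $(\nu,F)$ is *legal* if $F$ is admissible and $\nu$ is a nonzero measure supported on points of $X\cap E$ with $|x|^2\le r+\Delta$. Its *weight* is
$$\operatorname{wt}(\nu,F)=|\nu|\,e^{-H(F)/\lambda}\le|\nu|.$$

A legal pair is *stable* if $\mu=\nu/|\nu|$ satisfies the following conditions.

- **(S1)** $\|\mathbb E_\mu xx^T-I\|_F\le1/2$.
- **(S2)** $\mathbb E_\mu\langle A,xx^T-I\rangle^2\le8\lambda\|A\|_F^2$ for every symmetric $A$.
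- **(S3)** $\mathbb E_{x'\sim\mu}\exp\big(\langle x,x'\rangle^2/(8\lambda n)\big)\le2$ for every $x$ in the support.

Here $\|\cdot\|_F$ is the Frobenius norm. Note that $|x|^2\le2n$ on the support of a legal pair.

**Lemma 5.** Given a legal pair $(\nu,F)$, we can find in time $\operatorname{poly}(|X|,n,H(F))$ a stable pair $(\nu',F')$ with $\nu'\le\nu$ and
$$\operatorname{wt}(\nu',F')\ge e^{-(2\Delta+1)/\lambda}\operatorname{wt}(\nu,F).$$

*Proof.* We maintain a set $T$, initially the support of $\nu$, and a frame, initially $F$. At the start, and after each deletion from $T$, we restrict the frame to $\operatorname{span}T$. Put
$$Z=\sum_{x\in T}\nu(x)e^{(r-|x|^2)/\lambda},\qquad \mu(x)=\frac{\nu(x)e^{(r-|x|^2)/\lambda}}{Z}\quad(x\in T),\qquad \Psi=\lambda\ln Z-H .$$

Let $A^*$ maximize $\mathbb E_\mu\langle A,xx^T-I\rangle^2$ over symmetric $A$ with $\|A\|_F=1$. Finding $A^*$ is an eigenvector computation. The *tests* are the nonzero matrices among
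$$\pm I,\qquad \mathbb E_\mu xx^T-I,\qquad \pm A^*,\qquad xx^T\ \ (x\in T),$$
each scaled to Frobenius norm $1/4$. A test $B$ *fails* if
$$\mathbb E_\mu\exp\big(\langle B,xx^T-I\rangle/\lambda\big)>e^{1/(8\lambda)}.$$
To *update with $B$* means to replace the inner product by $\langle x,(I-B)x'\rangle$.

Repeatedly apply the first applicable rule below, and stop when none applies.

1. If the test $I/(4\sqrt r)$ fails, update with it.
2. If some $x\in T$ has $|x|^2>r+\Delta$, delete all such points.
3. If any other test fails, update with it.
4. If some $x\in T$ has $|x|^2<r-\Delta$, delete all such points.

*Admissibility.* Only rule 3 can increase lengths. It is applied when every point of $T$ has $|x|^2\le2n$, and it multiplies squared lengths by at most $5/4$. So every frame that occurs is admissible. By Lemma 4, $H\ge0$ throughout, and restricting the frame never decreases $\Psi$.

*Updates.* An update increases $\lambda\ln Z$ by more than $\operatorname{tr}B+1/8$. It changes $H$ by
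$$-\ln\det(I-B)\le\operatorname{tr}B+\|B\|_F^2=\operatorname{tr}B+1/16.$$
So it increases $\Psi$ by at least $1/16$.

*Deletions.* When rule 2 or 4 is applied, the corresponding test $\pm I/(4\sqrt r)$ does not fail. By Markov's inequality, the deleted points have $\mu$-mass at most $2e^{-\Delta/(4\lambda\sqrt n)}=2n^{-5}$. So $T$ stays nonempty, and $\Psi$ decreases by at most $n^{-4}$.

*Termination.* At most two deletions occur between changes of frame, and the dimension drops at most $n$ times. After $U$ updates we therefore have
$$\Psi\ge\Psi_0+U/16-2(U+n+1)n^{-4}\ge\Psi_0+U/32-1 .$$
Initially $\Psi_0\ge\lambda\ln|\nu|-\Delta-H(F)$, and at all times $\Psi\le\lambda\ln|\nu|+n$. Hence $U=O(n+H(F))$.

*Output.* Let $F'$ be the final frame and let $\nu'=e^{-\Delta/\lambda}Z\mu$. Rule 4 does not apply, so $\nu'\le\nu$. Rule 2 does not apply, so the pair is legal. Moreover,
$$\lambda\ln\operatorname{wt}(\nu',F')=\Psi-\Delta\ge\lambda\ln\operatorname{wt}(\nu,F)-2\Delta-1 .$$

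*Stability.* At the end, no test fails. Jensen's inequality, applied to the test in direction $\mathbb E_\mu xx^T-I$, gives (S1). The tests $\pm A^*/4$ give
$$1+\frac{\mathbb E_\mu\langle A^*,xx^T-I\rangle^2}{32\lambda^2}\le\mathbb E_\mu\cosh\frac{\langle A^*,xx^T-I\rangle}{4\lambda}\le1+\frac1{4\lambda},$$
which is (S2). The test $xx^T/(4|x|^2)$ gives $\mathbb E_{x'}\exp\big(\langle x,x'\rangle^2/(4\lambda|x|^2)\big)\le e^{3/(8\lambda)}\le2$. Since $|x|^2\le2n$, this implies (S3). ∎

**Corollary 6.** Given a legal pair $(\nu,F)$, we can find stable pairs $(\nu_j,F_j)$ with
$$\sum_j\nu_j\le\nu,\qquad \sum_j|\nu_j|\ge(1-n^{-2})|\nu|,\qquad \operatorname{wt}(\nu_j,F_j)\ge e^{-3\Delta/\lambda}\operatorname{wt}(\nu,F).$$
Each pair takes time $\operatorname{poly}(|X|,n,H(F))$.

*Proof.* While the remaining measure has mass above $n^{-2}|\nu|$, apply Lemma 5 to it in the frame $F$, and subtract the result. The weight bound holds because $n^{-2}e^{-(2\Delta+1)/\lambda}\ge e^{-3\Delta/\lambda}$. The process ends because the mass of each piece is at least its weight. ∎

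## 4. The estimator

In this section and the next, fix a stable pair with normalized measure $\mu$, and identify $E$ with $\mathbb R^r$. The dot product on $\mathbb C^r$ is bilinear, and $|\cdot|$ is the Hermitian norm.

Apply Cauchy–Schwarz to real and imaginary parts. Then (S1) and (S2) give, for every complex function $\psi$,
$$|\mathbb E_\mu\psi x|^2\le\tfrac32\mathbb E_\mu|\psi|^2,\qquad \|\mathbb E_\mu\psi\,(xx^T-I)\|_F^2\le8\lambda\,\mathbb E_\mu|\psi|^2.\tag{3}$$
For a unit vector $u$, (S1) and (S2) with $A=uu^T$ give
$$\tfrac12\le\mathbb E_\mu(u\cdot x)^2\le\tfrac32,\qquad \mathbb E_\mu(u\cdot x)^4\le10\lambda.\tag{4}$$

Write $\mathcal{CN}(w,t)$ for the Gaussian distribution on $\mathbb C^r$ with mean $w$ whose $2r$ real coordinates are independent with variance $t/2$.

**Lemma 7 (noise cancellation).** Let $1/\lambda\le\eta\le1$ and $t=(\eta/(\lambda n^2))^{1/3}$. Let $\zeta\sim\mathcal{CN}(0,t)$. For a complex function $\phi$ with $|\phi|\le1$, put
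$$D=\mathbb E_\mu\big[\phi(x)e^{i\zeta\cdot x}\big],\qquad Y=\mathbb E_\mu\big[\phi(x)(\zeta+ix)e^{i\zeta\cdot x}\big].$$
Then
$$\mathbb E_\zeta|D-\mathbb E_\mu\phi|^2=O(n^{-1/3}),\qquad \mathbb E_\zeta|Y-i\,\mathbb E_\mu\phi x|^2=O(\eta).$$

*Proof.* Let $x,x'$ be independent samples from $\mu$. Write
$$\omega=x\cdot x',\qquad s=t\omega,\qquad \sigma=|x|^2+|x'|^2-r,\qquad \Phi=\phi(x)\overline{\phi(x')}.$$
Then $|\omega|\le2n$ and $|\sigma|\le4n$. By (1), $tn\ge1$ and $\kappa:=1/(8\lambda nt^2)\ge n^{1/6}/8$.

*Moments of $\omega$.* By (4), $\mathbb E\omega^2=O(n)$ and $\mathbb E\omega^4=O(\lambda n^2)$. By (S3), $\mathbb Ee^{\kappa s^2}\le2$. Hence $\mathbb E[e^{|s|}\mathbf 1_{|s|>1}]\le2e^{1-\kappa}$, which is smaller than any inverse power of $n$. Therefore
$$\mathbb E[e^{|s|}\omega^2]=O(n),\qquad \mathbb E[e^{|s|}\omega^4]=O(\lambda n^2).\tag{5}$$

*Gaussian integration.* For $p,q\in\mathbb C^r$ we have $\mathbb E_\zeta e^{p\cdot\zeta+q\cdot\bar\zeta}=e^{tp\cdot q}$. By differentiation, inserting a factor $\zeta$, $\bar\zeta$ or $\zeta\cdot\bar\zeta$ multiplies the right side by $tq$, $tp$ or $tr+t^2p\cdot q$, respectively.

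Taking $p=ix$ and $q=0$ gives $\mathbb E_\zeta D=\mathbb E_\mu\phi$ and $\mathbb E_\zeta Y=i\,\mathbb E_\mu\phi x$. Taking $p=ix$ and $q=-ix'$ gives
$$\mathbb E_\zeta|D|^2=\mathbb E[\Phi e^s],\qquad \mathbb E_\zeta|Y|^2=\mathbb E\big[\Phi e^s\big((1+t^2)\omega-t\sigma\big)\big].$$

*Variance of $D$.* By (3) and (5), the variance is
$$\mathbb E[\Phi(e^s-1)]\le t|\mathbb E_\mu\phi x|^2+\mathbb E[s^2e^{|s|}]=O(t+t^2n)=O(n^{-1/3}).$$

*Variance of $Y$.* Taylor expansion gives
$$e^s\big((1+t^2)\omega-t\sigma\big)=\omega+t(\omega^2-\sigma)+\tfrac{t^2}2\,\omega(\omega^2-\sigma)+t^2\omega\big(1-\tfrac\sigma2\big)+R,$$
where $|R|\le t^3e^{|s|}(\omega^4+5n\omega^2)$. We multiply by $\Phi$ and bound the five expectations, using the identity $\omega^2-\sigma=\langle xx^T-I,\,x'x'^T-I\rangle$.

- The first is $|\mathbb E_\mu\phi x|^2=|\mathbb E_\zeta Y|^2$. It cancels in the variance.
- The second is $t\|\mathbb E_\mu\phi\,(xx^T-I)\|_F^2\le8t\lambda$, by (3).
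- The third is $\frac{t^2}2\sum_j\|\mathbb E_\mu\phi\,x_j(xx^T-I)\|_F^2\le4t^2\lambda\,\mathbb E_\mu|x|^2\le8t^2\lambda n$, again by (3).
- The fourth is $t^2$ times a sum of three Hermitian inner products of vectors $\mathbb E_\mu\psi x$ and $\mathbb E_\mu\psi'x$, with $\|\psi\|_\infty\|\psi'\|_\infty=O(n)$. By (3), it is $O(t^2n)$.
- The fifth is $O(t^3\lambda n^2)$, by (5).

Since $tn\ge1$, the variance is $O(t^3\lambda n^2)=O(\eta)$. ∎

## 5. Recovering the hyperplane

Let $u\in\mathbb R^r$ be an unknown unit vector, and let $a(x)=u\cdot x$. Let $\mathcal E$ consist of $1$ and the powers of two in $[1/\lambda,1/8]$. Let $C_0$ be a large absolute constant.

The following procedure tries to improve an estimate $v\in\mathbb R^r$ of $u$ whose error is at most $\delta$.

**Refine$(v,\delta,\eta)$**, for $\eta\in\mathcal E$:

1. If $\eta<1$, set $K=2C_0\sqrt\eta$. If $\eta=1$, choose $K$ uniformly from $\{1,\dots,N\}$.
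2. Draw $z\sim\mathcal{CN}(0,t)$, where $t=(\eta/(\lambda n^2))^{1/3}$.
3. With $\chi(x)=\exp\big(i(z+Kv/\delta)\cdot x\big)$, return
$$v'=v+\frac\delta K\operatorname{Re}\frac{\mathbb E_\mu[(z+ix)\chi(x)]-i\,\mathbb E_\mu x}{\mathbb E_\mu\chi(x)}.$$
If the denominator is zero, return $v$.

**Lemma 8.** Suppose that $|u-v|\le\delta$ and that one of the following holds:

- *(sparse case)* $\eta\le1/8$ and $\mu(|a|>\delta/n)\le\eta$;
- *(dense case)* $\eta=1$ and $\mu(|a|\le\delta/N)\ge\varepsilon$.

Then $|u-v'|\le\delta/2$ with probability at least $\exp(-\eta Q\ln^5n)$.

*Proof.* Put $\phi=e^{iKa/\delta}$. Call $K$ *good* if
$$\mathbb E_\mu|\phi-1|^2\le5\eta,\qquad K|\mathbb E_\mu\phi|\ge C_0\sqrt\eta,\qquad |\mathbb E_\mu\phi|\ge C_0n^{-1/6}.\tag{6}$$

In the sparse case, $|\phi-1|\le K/n$ outside a set of mass at most $\eta$. So $\mathbb E_\mu|\phi-1|^2\le4\eta+K^2/n^2\le5\eta$, and $|\mathbb E_\mu\phi|\ge1-2\eta-K/n\ge1/2$. Thus $K$ is good.

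In the dense case, the first condition of (6) is automatic. The Fejér kernel $\sum_{|j|<N}(1-|j|/N)e^{ijs}$ is nonnegative, and it is at least $N/2$ for $|s|\le1/N$. Averaging it at $s=a/\delta$ gives
$$\tfrac12\ln^2n\le\frac{\varepsilon N}2\le1+2\sum_{j=1}^{N-1}|\mathbb E_\mu e^{ija/\delta}|.$$
Since $\sum_{j<N}C_0/j=O(\log n)$, some $K<N$ satisfies $K|\mathbb E_\mu\phi|\ge C_0$. Since $N\le n^{1/6}$, this $K$ is good. It is chosen with probability $1/N$.

Now fix a good $K$, and let $w=K(u-v)/\delta$, so that $|w|\le K$. Write $z=w+\zeta$. Then $\chi(x)=\phi(x)e^{i\zeta\cdot x}$. In the notation of Lemma 7, the fraction in step 3 equals $w+(Y-i\,\mathbb E_\mu x)/D$. Hence
$$|v'-u|\le\frac\delta K\cdot\frac{|Y-i\,\mathbb E_\mu x|}{|D|}.\tag{7}$$

Suppose first that $z$ is drawn from $\mathcal{CN}(w,t)$. By Lemma 7 and Chebyshev's inequality, there is an absolute constant $C$ such that, with probability at least $1/2$,
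$$|D-\mathbb E_\mu\phi|\le Cn^{-1/6}\quad\text{and}\quad|Y-i\,\mathbb E_\mu\phi x|\le C\sqrt\eta .$$
By (3) and (6), we also have $|\mathbb E_\mu(\phi-1)x|\le3\sqrt\eta$. Take $C_0=4(C+3)$. On this event $|D|\ge|\mathbb E_\mu\phi|/2$, so the right side of (7) is at most
$$\frac{2(C+3)\sqrt\eta}{K|\mathbb E_\mu\phi|}\,\delta\le\frac\delta2.$$

In fact $z$ is drawn from $\mathcal{CN}(0,t)$. The density of $\mathcal{CN}(w,t)$ relative to $\mathcal{CN}(0,t)$ has second moment $e^{2|w|^2/t}$. By Cauchy–Schwarz, the same set of $z$ has probability at least $\frac14e^{-2K^2/t}$.

It remains to bound $K^2/t$, using (2). In the sparse case, since $\eta\ge1/\lambda$,
$$K^2/t=O\big(\eta\cdot\eta^{-1/3}\lambda^{1/3}n^{2/3}\big)=O\big(\eta(\lambda n)^{2/3}\big)=O(\eta Q).$$
In the dense case, $K^2/t\le N^2\lambda^{1/3}n^{2/3}=O(Q\ln^4n)$. The factors $1/4$ and $1/N$ are absorbed because $\eta Q\ge1$. ∎

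For a pair $(v,\delta)$, define the *slab*
$$S(v,\delta)=\{x\in\operatorname{supp}\mu:\ |v\cdot x|\le\delta\sqrt{2n}\}.$$
If $|u-v|\le\delta$, then on the support of $\mu$ we have
$$\operatorname{sign}a(x)=\operatorname{sign}(v\cdot x)\ \text{ outside the slab},\qquad |a(x)|\le3\delta\sqrt n\ \text{ inside it}.\tag{8}$$

Put $Q'=Q\ln^9n$. The next lemma says that we can either reach a margin or determine the sign on an $\Omega(\eta)$ fraction of the mass. The logarithm of the list size is proportional to $\eta$, which will keep the recursion small.

**Lemma 9.** In time $\operatorname{poly}(|X|)\,e^{O(Q')}$, we can generate random lists $\mathcal L_\eta$, for $\eta\in\mathcal E$, of pairs $(v,\delta)$, with $|\mathcal L_\eta|\le e^{\eta Q'}$ and the following property.

For each unit vector $u$, with probability at least $1-n^{-2}$, some list $\mathcal L_\eta$ contains a pair with $|u-v|\le\delta$ that satisfies at least one of:

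- **(A)** $\mu(S(v,\delta))\le1-\eta/320$;
- **(B)** $\mu(|a|\le\delta/N)<\varepsilon$.

*Proof.* An *$\eta$-run* starts from $(v,\delta)=(0,1)$. It then replaces $(v,\delta)$ by $(\mathrm{Refine}(v,\delta,\eta),\delta/2)$, a total of $\lfloor\ln^3n\rfloor$ times. Let $\mathcal L_\eta$ contain all pairs seen in $\lceil\exp(2\eta Q\ln^8n)\rceil$ independent $\eta$-runs. The size and time bounds follow.

Let $p(\theta)=\mu(|a|>\theta)$. By (4) and Cauchy–Schwarz, $\frac12\le\frac14+\sqrt{10\lambda\,p(1/2)}$. So $p(1/2)\ge1/(160\lambda)$.

Put $\theta_j=n^{-2j}/2$. Since $p\le1$, some $j$ with $0\le j\le\log_2(160\lambda)$ satisfies
$$p(\theta_{j+1})\le2p(\theta_j).$$
Let $\delta_*$ be the largest power of two with $3\delta_*\sqrt n\le\theta_j$. Then $\delta_*/n\ge\theta_{j+1}$ and $\log(1/\delta_*)=O(\log^2n)$. By (8), every $v$ with $|u-v|\le\delta_*$ satisfies
$$\mu(S(v,\delta_*))\le1-p(\theta_j).$$

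*Case 1: $p(\theta_{j+1})\le1/8$.* Let $\eta$ be the least power of two that is at least $\max\{p(\theta_{j+1}),1/\lambda\}$. Then $\eta\le1/8$ and $\eta\le320\,p(\theta_j)$. The sparse hypothesis holds at every scale $\delta\ge\delta_*$. So an $\eta$-run whose steps all succeed down to scale $\delta_*$ gives (A).

*Case 2: $p(\theta_{j+1})>1/8$.* Then $p(\theta_j)>1/16$. Take $\eta=1$. If the dense hypothesis holds at all the scales $1,\frac12,\dots,2\delta_*$, then a run whose steps all succeed down to $\delta_*$ gives (A). Otherwise, consider the first scale at which it fails. A run whose steps all succeed down to that scale gives (B).

In both cases, Lemma 8 shows that one run gives the required pair with probability at least $\exp(-\eta Q\ln^8n)$. The probability that all runs fail is less than $n^{-2}$. ∎

## 6. Proof of Theorem 3

We use a standard polynomial approximation of the sign function (for example, [GSLW19, Lemma 25]). For $0<\gamma,\varepsilon<1/2$, there is a real polynomial $P$ of degree $O(\gamma^{-1}\log(1/\varepsilon))$ such that $|P|\le1$ on $[-1,1]$ and $|P(s)-\operatorname{sign}s|\le\varepsilon$ for $\gamma\le|s|\le1$.

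Take $\gamma=1/(3N\sqrt n)$. The degree of $P$ is then $d=\tilde O(\sqrt n/\varepsilon)=\tilde O(Q)$.

### The construction

For a measure $\nu\le\nu_0$, write $\rho_\nu(x)=\nu(x)/\nu_0(x)$. The following procedure takes a legal pair and a budget $\beta$.

**Build$(\nu,F,\beta)$.** If $\beta\le0$, return. Otherwise, split $(\nu,F)$ into stable pairs $(\nu_j,F_j)$ by Corollary 6, and generate the lists of Lemma 9 for each pair. For every $j$, every $\eta\in\mathcal E$ and every $(v,\delta)$ in the list $\mathcal L_\eta$ of piece $j$, let $S=S(v,\delta)$ and do the following.

1. Output the function $\rho_{\nu_j}\mathbf 1_{X\setminus S}\operatorname{sign}(v\cdot x)$.
2. Output $\rho_{\nu_j}\mathbf 1_S\,q$ for every monomial $q$ of degree at most $d$ in the original coordinates.
3. If $\nu_j(S)\ge\varepsilon|\nu_j|$, call Build$(\nu_j|_S,F_j,\beta-\eta)$ with fresh randomness.

These functions are taken to be zero outside the support of $\nu_j$.

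Let $F_0$ be $\mathbb R^n$ with the norm $2^{-b}\|x\|_2$. Then $(\nu_0,F_0)$ is legal, and $H(F_0)=n\ln(9n)+2nb\ln2$. We run Build$(\nu_0,F_0,\beta_0)$ with $\beta_0=320\ln(1/\varepsilon)$.

### Size and running time

Each recursive call lowers the budget by at least $1/\lambda$, so pieces are created at no more than $\lambda\beta_0+1$ levels. Splitting multiplies the weight by at least $e^{-3\Delta/\lambda}$. Restricting to a slab in step 3 multiplies it by at least $\varepsilon$. So every piece has weight, and hence mass, at least
$$m_*=e^{-H(F_0)/\lambda}\big(\varepsilon e^{-3\Delta/\lambda}\big)^{\lambda\beta_0+1}=\exp\big(-\tilde O(nb/\lambda+\lambda\sqrt n)\big)=e^{-\tilde O(Q)}.$$
The initial height $H(F_0)$ is paid only once along the recursion. Since masses are at most $1$, every piece also has height at most $\lambda\ln(1/m_*)=\operatorname{poly}(n)$.

Define $M(\beta)=0$ for $\beta\le0$, and otherwise
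$$M(\beta)=\sum_{\eta\in\mathcal E}e^{\eta Q'}\big(1+M(\beta-\eta)\big).$$
A call Build$(\nu,F,\beta)$ and its descendants process at most $(|\nu|/m_*)M(\beta)$ list entries. This follows by induction, because $|\nu_j|\ge m_*$ and $\sum_j|\nu_j|\le|\nu|$.

Since $\sum_{\eta\in\mathcal E}e^{-\eta Q'}\le1/2$, a second induction gives $1+M(\beta)\le e^{2Q'(\beta+1)}$ for all $\beta>-1$. So $e^{\tilde O(Q)}$ entries are processed in total. Each contributes at most $1+(n+1)^d=e^{\tilde O(Q)}$ functions. This proves the size and time bounds.

### Approximation

Fix $h=\operatorname{sign}(a)$, and let $e(\beta)=e^{-\beta/320}+4\varepsilon$.

**Claim.** The span of the functions output by Build$(\nu,F,\beta)$ and its descendants contains a function $g$ with
$$|g|\le\rho_\nu\quad\text{and}\quad\mathbb E\,\|g-\rho_\nu h\|_{L^1(\nu_0)}\le e(\beta)|\nu|.$$

We use induction on the recursion. If $\beta\le0$, take $g=0$.

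Otherwise, consider a piece $(\nu_j,F_j)$. In its frame, after multiplying $a$ by a positive constant, we have $a(x)=u\cdot x$ for a unit vector $u$. We define a function $g_j$ with $|g_j|\le\rho_{\nu_j}$, and call $\|g_j-\rho_{\nu_j}h\|_{L^1(\nu_0)}/|\nu_j|$ its *relative error*.

If the lists fail for $u$, take $g_j=0$. This has probability at most $n^{-2}$ and gives relative error $1$.

Otherwise, take the pair $(v,\delta)\in\mathcal L_\eta$ given by Lemma 9. Outside its slab $S$, use the function from step 1, which is exact by (8). Inside $S$ there are three cases.

- *(B) holds.* Use $\rho_{\nu_j}\mathbf 1_S\,P\big(a/(3\delta\sqrt n)\big)$, which lies in the span of the functions from step 2. By (8), the argument of $P$ lies in $[-1,1]$. The polynomial has error at most $\varepsilon$ where $|a|>\delta/N$, and at most $2$ elsewhere. The relative error is at most $3\varepsilon$.
- *Only (A) holds, and $\nu_j(S)<\varepsilon|\nu_j|$.* Use $0$. The relative error is at most $\varepsilon$.
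- *Only (A) holds, and $\nu_j(S)\ge\varepsilon|\nu_j|$.* Use the function given by the recursive call. The expected relative error is at most
$$(1-\eta/320)\,e(\beta-\eta)\le e(\beta)-\varepsilon\eta/80 .$$

By (1), $\varepsilon\eta\ge n^{-2/3}$. So each of these three bounds is at most $e(\beta)-2n^{-2}$.

Set $g=\sum_jg_j$. Then $|g|\le\rho_\nu$. The failure of lists and the mass left over by Corollary 6 each add at most $n^{-2}|\nu|$ to the expected error. This proves the claim.

At the root, $\rho_{\nu_0}=1$ and $e(\beta_0)=5\varepsilon$. Theorem 3 follows. ∎

## 7. From approximation to learning

The space $\mathcal V$ is defined only on the given points. We therefore include the test point among them and use leave-one-out stability, as in [BE02].

**Proof of Theorem 1.** Apply Theorem 3 with accuracy $\varepsilon/k$. Let $\mathcal V_k$ be the span of all products of at most $k$ output functions. Its dimension is at most a known bound $L=2^{\tilde O(kQ(n,b,\varepsilon/k))}$, which does not depend on the number of points.

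Let $f=G(h_1,\dots,h_k)$ be an optimal function in the class. The multilinear extension of $G$ maps $[-1,1]^k$ into $[-1,1]$, and it is $1$-Lipschitz in each coordinate. Substitute the approximations of $h_1,\dots,h_k$ into it. This gives $g^*\in\mathcal V_k$ with $|g^*|\le1$ and $\mathbb E\|g^*-f\|_{L^1(\nu_0)}\le5\varepsilon$.

Let $m=\lceil L/\varepsilon^2\rceil$. The learner draws labeled examples $(x_1,y_1),\dots,(x_{m-1},y_{m-1})$. Given a test point $x_m$, it builds $\mathcal V_k$ for the empirical distribution of $x_1,\dots,x_m$, and views $\mathcal V_k$ as a subspace of $\mathbb R^m$. Define
$$J(g)=\sum_{j=1}^m|g_j-y_j|+\varepsilon\|g\|_2^2,\qquad J_i(g)=J(g)-|g_i-y_i| .$$
Let $\hat g$ and $g^{(i)}$ minimize $J$ and $J_i$ over $\mathcal V_k$. The learner computes $g^{(m)}$, which does not depend on $y_m$. It predicts $\operatorname{sign}(g^{(m)}_m-\tau)$, with $\tau$ uniform in $[-1,1]$. The prediction is wrong with probability at most $|g^{(m)}_m-y_m|/2$.

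Let $\Pi$ be the orthogonal projection onto $\mathcal V_k$, and let $\xi=g^{(i)}-\hat g$. By strong convexity, both $J(g^{(i)})-J(\hat g)$ and $J_i(\hat g)-J_i(g^{(i)})$ are at least $\varepsilon\|\xi\|_2^2$. Adding the two inequalities gives $2\varepsilon\|\xi\|_2^2\le|\xi_i|$. Also $\xi_i^2\le\Pi_{ii}\|\xi\|_2^2$, because $\xi\in\mathcal V_k$. Hence $|\xi_i|\le\Pi_{ii}/(2\varepsilon)$.

Since $\operatorname{tr}\Pi\le L$ and $J(\hat g)\le J(g^*)$, we obtain
$$\sum_i|g^{(i)}_i-y_i|\le J(\hat g)+\frac L{2\varepsilon}\le\sum_i|g^*_i-y_i|+\frac32\varepsilon m .$$

The construction depends only on the multiset of points and on independent randomness. By exchangeability, the $m$ terms on the left have the same expectation. The expected error of the prediction is therefore at most
$$\tfrac12\big(2\,\mathrm{OPT}+5\varepsilon+\tfrac32\varepsilon\big)\le\mathrm{OPT}+4\varepsilon .$$

Fixing the training sample and the randomness gives a hypothesis that can be evaluated within the stated time. By Markov's inequality, its error is at most $\mathrm{OPT}+5\varepsilon$ with probability $\Omega(\varepsilon)$. Generate $O(1/\varepsilon)$ independent hypotheses, and select the best on a fresh sample of size $\operatorname{poly}(1/\varepsilon)$. With probability $0.99$, its error is at most $\mathrm{OPT}+6\varepsilon$. Rescaling $\varepsilon$ completes the proof. ∎

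**Proof of Corollary 2.** (a) If $f=\operatorname{sign}(\sum_iw_ih_i)$, then $f\cdot\sum_iw_ih_i\ge1$ pointwise. So under every distribution, some $\pm h_i$ has error at most $\frac12-\frac1{2W}$. Theorem 1 with accuracy $1/(4W)$ is then a weak learner with advantage $1/(4W)$. Boosting [Fre95] turns it into a PAC learner whose running time is polynomial in $W$, $1/\varepsilon$ and the time of the weak learner. Intersections and majorities of $k$ halfspaces have $W=O(k)$, since constant functions are halfspaces.

(b) Let $b=\lceil\log_2(\sqrt n/\gamma)\rceil$, and round each coordinate to a multiple of $2^{-b}$. Each point moves by at most $\gamma$. So on the rounded data, the best halfspace has error at most $\mathrm{OPT}_\gamma$. Multiply the points by $2^b$ and apply Theorem 1. ∎

## 8. Open problems

The precision $b$ enters the construction only through the initial height $H(F_0)$. We do not know whether subexponential agnostic learning is possible for real examples of unbounded precision. We also have no reason to believe that the exponent $4/5$ is optimal. It comes from balancing the splitting cost $n/\lambda$ against the recovery cost $(\lambda n)^{2/3}$, and the latter is governed by the fourth-moment term in Lemma 7.
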